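# Short pants decompositions of large genus hyperbolic surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed hyperbolic surface of genus $g$ has a pants decomposition whose curves have length $O(\sqrt g\,\log^5 g)$. This establishes Buser's square root conjecture up to the logarithmic factor and determines the growth exponent of Bers' constant. The proof is by surgery on ribbon graphs.

## 1. Introduction

A *pants decomposition* of a closed orientable hyperbolic surface of genus $g\ge2$ is a family of $3g-3$ disjoint simple closed geodesics. It cuts the surface into three-holed spheres. Bers [Ber85] proved that the geodesics can be chosen with lengths bounded in terms of $g$ alone. The optimal bound $\mathfrak B_g$ is called *Bers' constant*. It measures how much of a Fenchel–Nielsen chart is needed to cover moduli space.

The growth of $\mathfrak B_g$ is a long-standing problem. To our knowledge, the best bounds so far are
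$$\sqrt{6g}-2\;\le\;\mathfrak B_g\;\le\;4\pi(g-1).\tag{1.1}$$
The lower bound is due to Buser [Bus92, Chapter 5]. The upper bound is due to Parlier [Par24], who improved the constant in the linear bounds of [BS92, Bus92]. Buser conjectured that $\mathfrak B_g=O(\sqrt g)$.

### 1.1. The results

We show that the exponent predicted by Buser is correct. Throughout, $C$ denotes an absolute constant.

**Theorem A.** *For every $g\ge2$ we have $\mathfrak B_g\le C\sqrt g\,(\log g)^5$. In particular, by (1.1),*
$$\lim_{g\to\infty}\frac{\log\mathfrak B_g}{\log g}=\frac12 .$$

We do not remove the logarithmic factor, so the conjecture in its exact form is not proved here. Theorem A follows from a statement on ribbon graphs in which the genus does not appear.

**Theorem B.** *Consider a connected ribbon graph with at most $n$ faces, $n\ge2$, all of degree at most $3$. Its thickening can be cut into discs, annuli and pairs of pants by disjoint simple closed curves, each homotopic to a closed walk with at most $C\sqrt n\,(\log n)^5$ edges.*

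The bound extends to surfaces with cusps, uniformly in both parameters.

**Corollary C.** *Every complete orientable hyperbolic surface of finite area $\mathcal A$ has a pants decomposition whose curves have length at most $C\sqrt{\mathcal A}\,(\log\mathcal A)^5$.*

### 1.2. Related works and proof strategy

Square root bounds were known for punctured spheres and hyperelliptic surfaces [BP12], and for many cusps in fixed genus, with a constant depending on the genus [BPS12]. For triangulations of genus $g$ with $n$ triangles, Colin de Verdière, Hubard and de Mesmay [CHM15] obtain curves of length $O(\sqrt{gn})$. Guth, Parlier and Young [GPY11] show that the *total* length of any pants decomposition of a random hyperbolic surface is at least $g^{7/6-\varepsilon}$. Theorem A lowers the general upper bound for this total from $O(g^2)$ to $O(g^{3/2}\log^5g)$.

Our setting resembles that of Barazer, Giacchetto and Liu [BGL23], which builds on [ABCGLW]. A ribbon graph is treated as a surface with a length function on curves. Its subsurfaces are again ribbon graphs, and the total boundary length is twice the total edge length. They use this calculus to carry a hyperbolic theorem of Mirzakhani and Petri over to ribbon graphs. We go in the opposite direction. Our argument is deterministic and does not need their volume asymptotics.

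As in the classical proofs of (1.1), we cut along one arc at a time, and each cut removes a pair of pants. The pants curves are then the faces of the successive ribbon graphs. Their total length may be of order $g$, and the problem is to keep each of them short. There are three steps.

1. Suppose the total face length is $mL$ and each face has length at most $L$. Sort the faces into about $m$ groups. Some two groups carry a proportion of order $m^{-2}$ of the edges. We delete all these edges, and restore the bound $L$ with a bounded number of *shortcuts*. Altogether only about $m^2$ shortcuts are needed.
2. The shortcuts must be short and disjoint. An embedded switching network with about $m^2$ inputs provides them. It also provides a smaller network, which is used to decompose what remains.
3. A region of size $a$ and Cheeger constant $h$ splits into better connected regions along curves of total length about $ha$. It also contains a network of size about $h^2a$. With $m\approx ha/L$, this network is large enough as soon as $L\gtrsim\sqrt a$.

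The graph-theoretic tools are borrowed. The network is that of Beneš [Ben65]. Lemma 3.3 is the argument of Plotkin, Rao and Smith [PRS94]; see also [Kri19]. The partition in Section 3.3 follows the hierarchical decompositions of Räcke [Räc02].

### 1.3. Outlook

Two questions remain.

**Problem 1.** Remove the logarithmic factor from Theorem A.

**Problem 2.** Find the growth exponent of the largest total pants length in genus $g$. It now lies between $7/6$ and $3/2$.

## 2. Background

In this section we fix our conventions, reduce the hyperbolic statements to Theorem B, and recall the Beneš network.

### 2.1. Ribbon graphs and the length function

We describe the ribbon graph of Theorem B through its dual. Let $S$ be a closed oriented surface, and let $G\subset S$ be a connected graph of maximal degree at most $3$ whose complementary regions are discs. Write $V$ for its vertex set. Let $\Sigma$ be $S$ with a small open disc removed around each vertex. Then $\Sigma$ is the thickening of the ribbon graph dual to $G$.

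Paths and embedded graphs are taken in general position with respect to $G$. The *length* $\ell(\gamma)$ of a path is its number of crossings with $G$. A closed curve of length $\ell$ is homotopic in $\Sigma$ to a closed walk with $\ell$ edges in the dual ribbon graph.

A *subsurface* is a compact surface $P\subset\Sigma$, possibly disconnected, whose boundary is transverse to $G$. The components of $P\cap G$ are its *rungs*, and those of $P\setminus G$ are its *cells*. They are the edges and vertices of a graph $\Gamma(P)$, and
$$\ell(\partial P)=2\,\#\{\text{rungs of }P\}.\tag{2.1}$$
Distances in $P$ are measured along paths in $P$, so they are graph distances in $\Gamma(P)$. An *arc* in $P$ is a properly embedded interval, and its endpoints are its *feet*.

**Lemma 2.1.** *Let $I\subset\partial P\setminus G$ be an interval. Let $x_1,\dots,x_p$ be distinct points of $\partial P\setminus(G\cup I)$ within distance $t$ of $I$. Then they can be joined to $I$ by disjoint arcs of length at most $t$.*

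*Proof.* A breadth-first tree of $\Gamma(P)$ gives a tree embedded in $P$, rooted on $I$ and with leaves $x_i$, whose paths from the root have length at most $t$. Its regular neighbourhood is a disc. In this disc, run parallel strands from the leaves to the root. ∎

### 2.2. Cutting along arcs

We call $P$ *$\Lambda$-decomposable* if its boundary curves have length at most $\Lambda$, and it can be cut into discs, annuli and pairs of pants by disjoint simple closed curves of length at most $\Lambda$. A union of $\Lambda$-decomposable subsurfaces glued along boundary curves is $\Lambda$-decomposable.

To *cut* along an arc or a rung is to remove a thin open neighbourhood of it. As $S$ is oriented, the effect on the boundary depends only on the feet. If they lie on different curves, these curves merge. If they lie on the same curve, it splits into two, each made of one of the two paths between the feet and one side of the arc. Cutting a rung lowers $\ell(\partial P)$ by $2$. Cutting an arc of length $t$ raises it by $2t$.

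**Lemma 2.2.**

1. *Let $P'$ be obtained by cutting $P$ along an arc or a rung. If $P'$ is $\Lambda$-decomposable and the boundary curves of $P$ have length at most $\Lambda$, then $P$ is $\Lambda$-decomposable.*
2. *If $\ell(\partial P)\le\Lambda$, then $P$ is $\Lambda$-decomposable.*

*Proof.* For (1), push $\partial P'$ slightly into $P'$. The region between these curves and $\partial P$ consists of annuli and one pair of pants.

For (2), cut all rungs in turn. The total boundary length decreases at each step. The final surface is planar and all its curves have length zero, so (1) applies repeatedly. ∎

### 2.3. Connection with hyperbolic surfaces

A *trigon* is either a geodesic triangle, or an annulus bounded by a closed geodesic on one side and by two geodesic arcs on the other.

**Theorem 2.3** (Buser [Bus92, Theorem 4.5.2]). *Every closed orientable hyperbolic surface has a triangulation by trigons whose sides have length at most $\log4$ and whose areas are at least $0.19$.*

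*Proof of Theorem A, assuming Theorem B.* Triangulate the surface $X$ in this way, with at most $67g$ trigons. Cut along the closed sides and cap each resulting boundary curve with a disc. Each component becomes a map whose faces are triangles and bigons. Apply Theorem B to it, taking the caps as the discs removed from the bigons.

Together with the closed sides and the boundaries of the removed discs, we obtain disjoint simple closed curves cutting $X$ into discs, annuli and pairs of pants. Each is homotopic in $X$ to a curve of hyperbolic length $O(\sqrt g\log^5g)$.

As long as some piece is a disc or an annulus, merge it with a different adjacent piece along one curve. Such a neighbour exists because $g\ge2$, and all pieces remain planar with at most three boundary curves. We end with a decomposition into pairs of pants, and pass to geodesic representatives. ∎

*Proof of Corollary C.* Suppose the surface has genus $g$ and $p\ge1$ cusps. Keeping its Fenchel–Nielsen coordinates, replace the cusps by geodesics of length $\varepsilon$ and double the result. Apply Theorem A to this closed surface of genus $2g+p-1$.

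For small $\varepsilon$, the collar lemma shows that no pants curve crosses the $p$ seams. The seams therefore belong to the decomposition, and the other curves avoid their standard collars. As $\varepsilon\to0$, the complement of the collars in one half converges, in the bi-Lipschitz sense, to the complement of the standard cusp neighbourhoods in the original surface. Transport the curves for $\varepsilon$ small enough. ∎

### 2.4. The Beneš network

**Theorem 2.4** ([Ben65]; see [Lei92, Section 3.2]). *For each $d\ge1$ there is a simple graph made of $2d+1$ levels of $2^d$ vertices, each vertex having two neighbours in each adjacent level, with the following property. Every bijection from the first level (the inputs) to the last level (the outputs) is realised by vertex-disjoint paths with $2d$ edges.*

For $N=2^{d-1}$, define $\mathsf R_N$ by adding to this graph a perfect matching of the outputs and a complete binary tree whose leaves are the inputs. We call the root of the tree the root of $\mathsf R_N$. The graph $\mathsf R_N$ has maximal degree at most $4$, size $O(Nd)$ and diameter $O(d)$.

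Any pairing of the $2N$ inputs is realised by vertex-disjoint paths with $4d+1$ edges, none in the tree: send paired inputs to matched outputs.

## 3. The combinatorial Bers constant

### 3.1. Setup

Subdividing each edge twice, we may assume that $G$ is simple. This multiplies $|V|$ by at most $4$, and the additional discs can be glued back at the end. Let $n\ge|V|$ and set
$$\lambda=\log n,\qquad L=\kappa\sqrt n\,\lambda^5 .$$
Here $\kappa$ is a large absolute constant. The constants $c_i\ge1$, and those implied by $O(\cdot)$, do not depend on $\kappa$. Since $n$ is only an upper bound for $|V|$, we may assume it is large in terms of all the constants. In particular $L\le n$. We shall prove that $\Sigma$ is $4L$-decomposable, which gives Theorem B.

A boundary curve is *long* if its length exceeds $L$. An *$r$-trimming* of $P$ is a subsurface without long boundary curves, obtained by cutting $P$ along disjoint arcs such that:

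- each arc has length at most $r$ and has both feet on one long curve of $P$;
- the total length of the arcs is at most that of the long curves of $P$.

If $P$ has no long curve, its only trimming is $P$ itself.

Let $N\le n$ be a power of two and let $\rho\ge1$. An *$(N,\rho)$-router* in $P$ is a copy of $\mathsf R_N$ embedded in the interior of $P$, whose edges have length at most $\rho$, and which is within distance $\rho$ of every cell of $P$.

The following result carries out the first two steps of the strategy. It is proved in Section 4.

**Theorem 3.1** (Main estimate). *There are absolute constants $c_0,c_1,c_2$ with the following property. For $m\ge1$, let $N(m)$ be the least power of two that is at least $c_1m^2\lambda^2$. Suppose that $P$ has an $(N(m),\rho)$-router and that*
$$\ell(\partial P)\le mL,\qquad c_2\,m\rho\lambda^6\le L .\tag{3.1}$$
*Then $P$ has a $4L$-decomposable $(c_0\rho\lambda^2)$-trimming.*

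In the rest of this section we divide $\Sigma$ into subsurfaces to which either Theorem 3.1 or Lemma 2.2(2) applies.

### 3.2. Expansion estimates

For disjoint $A,A'\subset V$, let $e(A,A')$ be the number of edges between them. For $Y\subset V$, write $G[Y]$ for the induced subgraph, and put
$$b(Y)=e(Y,V\setminus Y),\qquad h(Y)=\min_{U\subset Y,\ 0<|U|\le|Y|/2}\frac{e(U,Y\setminus U)}{|U|}.$$
For a singleton we set $h(Y)=\infty$. Otherwise $h(Y)\le3$.

**Lemma 3.2.** *Let $0<h\le3$ and $D=40\lambda/h$. If $h(W)\ge h/4$, then any two vertices of $W$ are joined in $G[W]$ by a path with at most $D$ vertices.*

*Proof.* A ball containing at most half of $W$ grows by a factor at least $1+h/12$ when its radius increases by one. Hence all balls of radius $\lceil14\lambda/h\rceil$ contain more than half of $W$, and any two of them meet. ∎

A *model* of a graph $H$ in $G[Y]$ assigns disjoint connected *branch sets* to the vertices of $H$, so that adjacent vertices have adjacent branch sets.

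**Lemma 3.3.** *Let $a=|Y|\ge2$, $h=h(Y)>0$ and $D=40\lambda/h$. Every simple graph $H$ of maximal degree at most $4$, with at most $ha/(100D)$ vertices, has a model in $G[Y]$ whose branch sets have at most $4D$ vertices each.*

*Proof.* We maintain a partition $Y=A\sqcup B\sqcup W$, starting from $W=Y$. The set $B$ is the union of the branch sets of a model of an induced subgraph of $H$, each of size at most $4D$. Thus $|B|\le ha/25$. We also maintain $e(A,W)\le h|A|/4$.

While $|A|<a/3$ and the model is incomplete, the set $W$ is nonempty, and we apply the first available rule below.

1. If a branch set has no neighbour in $W$, move it to $A$.
2. If $h(W)<h/4$, choose a nonempty $U\subset W$ with $|U|\le|W|/2$ and $e(U,W\setminus U)<h|U|/4$, and move it to $A$.
3. Choose a vertex $x$ of $H$ without a branch set. For each neighbour of $x$ having a branch set, choose a vertex of $W$ adjacent to that set. By Lemma 3.2, these at most four vertices lie in a nonempty connected subset of $W$ of size at most $4D$. Make it the branch set of $x$.

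Each rule preserves the conditions. The first two enlarge $A$ and the third enlarges the model, so the process stops.

Suppose it stops with $|A|\ge a/3$. The last step added at most $\max(|W|/2,\,ha/25)$ vertices, so $|A|\le2a/3$. But then
$$\frac{ha}3\le e(A,Y\setminus A)\le\frac h4|A|+3|B|\le\frac{ha}6+\frac{3ha}{25},$$
which is false. Hence the model is completed. ∎

### 3.3. Decomposing a region

For $Y\subset V$, take a regular neighbourhood of $G[Y]$ in $S$ whose interior contains the discs removed at the vertices of $Y$. Let $\Sigma_Y$ be its intersection with $\Sigma$. The boundary of $\Sigma_Y$ consists of $|Y|$ circles of length at most $3$, and of *outer* curves of total length $b(Y)$.

Call $Y$ *admissible* if $h(Y)>0$ and $b(Y)\le4\lambda\,h(Y)\,|Y|$.

**Proposition 3.4.** *There is an absolute constant $c_3$ such that, for $\kappa$ large enough and every admissible $Y$, the surface $\Sigma_Y$ has a $4L$-decomposable $(c_3\lambda^3/h(Y))$-trimming.*

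This implies Theorem B. Indeed, $V$ is admissible and $\Sigma_V$ has no long curve, so $\Sigma_V$ is $4L$-decomposable. The surface $\Sigma$ is obtained from it by attaching discs along curves of length zero.

*Proof.* We argue by induction on $a=|Y|$. If $a=1$, then $\Sigma_Y$ is an annulus with short boundary. Assume $a\ge2$, and write $h=h(Y)$ and $D=40\lambda/h$.

**The junction surface.** Given a partition of $Y$ into parts $Z$, choose the $\Sigma_Z$ disjoint, with outer curves in the interior of $\Sigma_Y$. Let $J$ be the closure of $\Sigma_Y\setminus\bigcup_Z\Sigma_Z$. It has one rung for each edge of $G$ that meets $Y$ and is not contained in a part. It therefore has at most
$$s=\sum_Zb(Z)$$
rungs. When the partition is refined we choose nested neighbourhoods. Then $J$ grows, its rungs persist, and distances in $J$ do not increase.

To *isolate* a vertex is to make it a part by itself. A subgraph of $G[Y]$ on isolated vertices can be pushed off $G$ into $J$, passing around the holes, so that each edge has length $O(1)$. This has two consequences.

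- If the vertices of a model from Lemma 3.3 are isolated, then $H$ embeds in $J$ with edges of length $O(D)$. To see this, contract a spanning tree of each branch set and run the incident edges in parallel along it.
- If the vertices of a path with at most $D$ vertices are isolated, then the cells around its two ends are within distance $O(D)$ in $J$.

Fix an integer $\sigma=O(D)$ that is at least $24D$ and at least both of these bounds. Put $\rho=4\sigma$. As $\rho=O(\lambda/h)$, we can fix an absolute constant $c_3$ such that
$$c_0\rho\lambda^2\le c_3\lambda^3/h.\tag{3.2}$$

Set $m=132\,c_3\lambda^3ha/L$. If $m\ge1$, then $a\le n$ and the definition of $L$ give
$$m\rho=O\Big(\frac{L}{\kappa^2\lambda^6}\Big),\qquad N(m)=O\Big(\frac{h^2a}{\kappa^2\lambda^2}\Big).$$
For $\kappa$ large, it follows that $N(m)\le n$ and that the second inequality of (3.1) holds. In particular $2\sigma\le L$. Moreover, $\mathsf R_{N(m)}$ has $O(N(m)\lambda)$ vertices, which is at most $ha/(100D)=h^2a/(4000\lambda)$.

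**The partition.** Start from the partition $\{Y\}$. If $m\ge1$, take a model of $\mathsf R_{N(m)}$ from Lemma 3.3 and isolate its at most $ha/25$ vertices. Draw a copy $\mathsf R$ of $\mathsf R_{N(m)}$ in $J$, with edges of length at most $\sigma$ and with its root next to a vertex $v_0$.

Define
$$\mu(Z)=b(Z)+4c_3\lambda^3h\,|Z|,$$
and apply the following operations for as long as possible.

- *Splitting.* If a part $Z$ has $h(Z)<\mu(Z)/(4\lambda|Z|)$, split it along a cut attaining $h(Z)$.
- *Connecting* (only if $m\ge1$). Suppose a component of $J$ with more than $\sigma$ rungs has a cell at distance greater than $3\sigma$ from $\mathsf R$, possibly infinite. Choose a connected subgraph $E\subset\Gamma(J)$ with $\sigma$ edges that contains this cell. Choose a rung of $E$, and an endpoint $v\in Y$ of the corresponding edge of $G$. Isolate the vertices of a shortest path from $v$ to $v_0$ in $G[Y]$. There are at most $D$ of them, by Lemma 3.2.

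Before a connecting operation, all cells of $E$ are farther than $2\sigma$ from $\mathsf R$. Afterwards they are all within $2\sigma$. So the operation strictly refines the partition, and the subgraphs $E$ used at different times share no rung. The process therefore stops, after at most $s/\sigma$ connecting operations, where $s$ now refers to the final partition.

Every final part satisfies $h(Z)\ge\mu(Z)/(4\lambda|Z|)$. Hence it is admissible, and
$$h(Z)\ge c_3\lambda^2h.\tag{3.3}$$
In particular $Z\ne Y$.

To bound $s$, consider
$$\Phi=\sum_Z\mu(Z)\,(\lambda+\log|Z|).$$
Initially $\Phi\le2\lambda\mu(Y)$, and always $\Phi\ge\lambda s$. Separating from $Z$ a subset $U$ with $|U|\le|Z|/2$ changes $\Phi$ by at most
$$4\lambda\,e(U,Z\setminus U)-\mu(Z)\,|U|/|Z|.$$
So a splitting does not increase $\Phi$, and isolating a vertex increases it by at most $12\lambda$. Therefore
$$s\le2\mu(Y)+12\Big(\frac{ha}{25}+\frac{Ds}{\sigma}\Big).$$
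We have $\sigma\ge24D$, and $\mu(Y)\le8c_3\lambda^3ha$ by admissibility. It follows that
$$s\le4\mu(Y)+ha\le33c_3\lambda^3ha=mL/4.\tag{3.4}$$
Note also that $b(Y)\le s$.

**Conclusion.** If $m<1$, then $\ell(\partial J)\le2s<L$, and $J$ is $4L$-decomposable by Lemma 2.2(2). No $\Sigma_Z$ has a long curve, so each is $4L$-decomposable by induction. Hence so is $\Sigma_Y$, and it has no long curve.

Suppose $m\ge1$, and let $J_0$ be the component of $J$ containing $\mathsf R$. All its cells are within $3\sigma$ of $\mathsf R$. Every other component has at most $\sigma$ rungs, hence boundary length at most $L$, and is $4L$-decomposable. In particular, all long curves of $\Sigma_Y$ and of the $\Sigma_Z$ lie on $J_0$.

By induction and (3.3), each $\Sigma_Z$ has a $4L$-decomposable trimming $\Sigma'_Z$ along arcs of length at most $\lambda/h\le\sigma$. Let $P$ be the union of $J_0$ and the strips removed in these trimmings. The strips are attached to $J_0$, so $\mathsf R$ is an $(N(m),\rho)$-router in $P$. By the definition of a trimming and (3.4),
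$$\ell(\partial P)\le b(Y)+3s\le mL.$$

Theorem 3.1 now gives a $4L$-decomposable trimming $P'$ of $P$. The long curves of $P$ are exactly those of $\Sigma_Y$. Thus the union of $P'$, the $\Sigma'_Z$ and the other components of $J$ is a $4L$-decomposable trimming of $\Sigma_Y$. Its arcs have the required length by (3.2). ∎

## 4. Proof of Theorem 3.1

We first decide where shortcuts are needed, without constructing them. We then realise them with the router, and finally iterate.

### 4.1. Planning the shortcuts

**Lemma 4.1.** *Let $1\le m\le n$ and $r\ge1$ satisfy $800\,m\lambda r\le L$. Let $P$ be a subsurface with $\ell(\partial P)\le mL$, and let $F$ be a set of its rungs. There are at most $400\,m^2\lambda$ pairs of points of $\partial P\setminus G$, all points distinct, with the following property.*

*Join the pairs by any disjoint arcs of length at most $r$ that avoid $F$. Let $P_1$ be obtained by cutting $P$ along these arcs and along $F$. Then $P_1$ has no long boundary curve. Moreover, if $P_1$ is $4L$-decomposable, then $P$ has a $4L$-decomposable $r$-trimming.*

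*Proof.* The effect of a cut on the boundary depends only on its feet. We can therefore simulate a sequence of cuts before knowing the arcs.

Record each boundary curve as a cyclic word. Its letters are the ends of the uncut rungs of $P$, with weight $1$, and the sides of the arcs already cut, with weight $r$. Every letter is followed by an interval of the original boundary $\partial P$, in which new feet can be placed. For any choice of arcs as in the statement, the length of a curve is at most its weight.

A curve of weight $w>L$ can be *chopped* as follows. Since $r\le L/4$, it has a subword of weight between $L/2$ and $3L/4$. Place a pair of feet at the two ends of this subword, and cut. One new curve has weight at most $L$, and the other at most $w-L/4$. Hence curves of total weight $w$ can be turned into curves of weight at most $L$ with at most $4w/L$ arcs.

First chop the long curves of $P$. This uses at most $4m$ arcs. Since $r\le L/4$, their total length is at most that of the long curves, so the result is an $r$-trimming.

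We then proceed in rounds, each starting with all weights at most $L$. As long as at most $400m^2\lambda$ arcs have been used, the total weight is at most
$$mL+800m^2\lambda r\le2mL.$$
Sort the curves greedily into groups of weight at most $2L$, all but one of weight at least $L$. There are at most $3m$ groups. If $f$ rungs of $F$ remain, then some two groups, possibly equal, together carry both ends of at least $f/(9m^2)$ of them.

Cut these rungs one at a time. Only curves of the two groups are affected, and their total weight decreases. Every curve produced therefore has weight at most $4L$. End the round by chopping, which takes at most $16$ arcs.

Initially $f\le n^2$, so $F$ is exhausted within $19m^2\lambda$ rounds. The number of arcs never exceeds $4m+16\cdot19\,m^2\lambda<400m^2\lambda$, which justifies the bound on the total weight throughout.

All weights are at most $L$ at the end. They are at most $4L$ at every step from the trimming onwards. Repeated use of Lemma 2.2(1) completes the proof. ∎

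### 4.2. Routing the shortcuts

A *corner* of an embedded graph is the sector between two consecutive half-edges at a vertex. We also view it as an interval, disjoint from $G$, in the boundary of a thin regular neighbourhood of the graph.

**Lemma 4.2.** *Let $U$ be a thin regular neighbourhood of a copy of $\mathsf R_N$, $N\le n$, with edges of length at most $t$. Let $I\subset\partial U$ be a corner at the root. Any $k\le N$ pairs of distinct points of $I$ can be joined by disjoint arcs in $U$ of length $O(t\lambda)$.*

*Proof.* Run $2k$ disjoint parallel strands along the binary tree, from the given points to distinct inputs. The pairing of the points induces a pairing of these inputs. Realise it by vertex-disjoint paths as in Section 2.4. ∎

Such arcs can be used to draw graphs. Let $H$ be a connected ribbon graph, and let $I$ be a boundary interval disjoint from $G$. Contract a spanning tree of $H$, and list the remaining half-edges along $I$ in their cyclic order. This gives one pair of points for each remaining edge, and we call these pairs the *pattern* of $H$.

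If the pattern is joined by disjoint arcs of length at most $t$, then $H$ embeds, with its cyclic orders, with edges of length at most $t$. It suffices to draw the spanning tree in a thin half-disc along $I$.

We now pass from points on one corner to arbitrary boundary points. The difficulty is that the paths leading to the router may cross it. We therefore use the given router to draw a smaller one whose complement has small diameter.

**Proposition 4.3.** *There is an absolute constant $c_0$ with the following property. If $P$ has an $(N,\rho)$-router and $c_0k\lambda\le N$, then any $k$ pairs of distinct points of $\partial P\setminus G$ can be joined by disjoint arcs of length at most $c_0\rho\lambda^2$.*

*Proof.* Let $N_0$ be the least power of two that is at least $k$. Give $H=\mathsf R_{N_0}$ any ribbon structure. Number its corners $1,2,\dots$, with corner $1$ at the root. For each $i\ge2$, add an edge from corner $i$ to corner $\lfloor i/2\rfloor$.

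The resulting ribbon graph $H^+$ has $O(k\lambda)$ edges, which is at most $N$ if $c_0$ is large. By Lemma 4.2 applied to its pattern, $H^+$ embeds in the interior of $P$ with edges of length $O(\rho\lambda)$.

Let $U$ be a thin regular neighbourhood of $H$, and let $Q=P\setminus\operatorname{int}U$. We claim that every cell of $Q$ is within $O(\rho\lambda^2)$ of corner $1$, the distance being measured in $Q$.

Indeed, $P$ has diameter $O(\rho\lambda)$, because it has an $(N,\rho)$-router. Starting from the given cell, follow a shortest path of $P$ towards $H$ until it first meets $U$. Then follow $\partial U$ along part of one edge to a corner. Finally, follow $O(\lambda)$ of the added edges to corner $1$. This path stays in $Q$ and has the claimed length.

By Lemma 2.1, the $2k$ given points can be joined to corner $1$ by disjoint arcs in $Q$ of length $O(\rho\lambda^2)$. Whatever the order in which they arrive, Lemma 4.2 applied to $H$ joins their ends inside $U$ according to the required pairing. These last arcs also have length $O(\rho\lambda^2)$. ∎

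### 4.3. Iterating over smaller routers

*Proof of Theorem 3.1.* Take $c_0$ from Proposition 4.3 and let $c_1=1300c_0$. Put
$$r=c_0\rho\lambda^2,\qquad\rho'=c\rho\lambda^3,\qquad m'=\frac m{c\lambda^3},$$
where the absolute constant $c\ge2$ is fixed below and $c_2$ is chosen after it. Observe that $m'\rho'=m\rho$. We argue by induction on $\lfloor m\rfloor$.

**Choosing the rungs.** Let $\Gamma_0\subset\Gamma(P)$ be the connected subgraph formed by the cells and rungs that meet the router. It has $O(m^2\rho\lambda^3)$ edges. Join all other cells to $\Gamma_0$ by a breadth-first forest, which has depth at most $\rho$.

Let $F$ be the set of rungs that lie neither in $\Gamma_0$ nor in the forest, and let $P_0$ be $P$ cut along $F$. The router is still an $(N(m),\rho)$-router in $P_0$.

**Choosing the arcs.** For $c_2\ge800c_0$, Lemma 4.1 applies to $P$, $F$ and $r$. It gives $p\le400m^2\lambda$ pairs of points, which we call the *cutting pairs*. We may regard them as points of $\partial P_0$.

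Choose short disjoint intervals $I_1,\dots,I_{2p+1}$ in $\partial P_0\setminus G$ that contain none of these points. The intervals $I_{2j}$ and $I_{2j+1}$ are placed immediately on either side of one point of the $j$-th pair, and $I_1$ is arbitrary. Add the following *auxiliary pairs*:

- for each $i\ge2$, a point of $I_i$ and a point of $I_{\lfloor i/2\rfloor}$;
- if $m'\ge1$, the pattern of $\mathsf R_{N(m')}$, with any ribbon structure, in a subinterval of $I_1$ free of other points.

For large $n$, the total number of pairs is
$$k\le3p+O(m'^2\lambda^3)\le1300\,m^2\lambda.$$
Thus $c_0k\lambda\le N(m)$, and Proposition 4.3 joins all the pairs by disjoint arcs in $P_0$ of length at most $r$.

Let $P_1$ be $P_0$ cut along the arcs of the cutting pairs only. By Lemma 4.1, it has no long curve, and it suffices to prove that it is $4L$-decomposable.

**The new router.** Every cell of $P_1$ is within $O(r\lambda)$ of $I_1$. To see this, follow a shortest path of $P_0$ towards $I_1$, which has length $O(\rho\lambda)$. If the path meets a cut arc, follow the side of that arc to the adjacent interval $I_i$. From there, $O(\lambda)$ auxiliary arcs lead to $I_1$.

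Fix $c$ so that this distance and $r$ are both at most $\rho'$. If $m'\ge1$, the arcs of the pattern then give an $(N(m'),\rho')$-router in $P_1$.

**Pruning.** Enlarge $\Gamma_0$ by the cells and rungs met by the $k$ arcs, and by the forest path from one foot of each arc to $\Gamma_0$. We obtain a connected subgraph $\Gamma_1\subset\Gamma(P_0)$, with at most $k(r+\rho)$ more edges than $\Gamma_0$. The rest of $\Gamma(P_0)$ consists of trees hanging from $\Gamma_1$, which no arc enters.

In $P_1$, cut the rungs of these trees, starting from the leaves. Each cut shortens one boundary curve and splits off a surface without rungs, which is $4L$-decomposable. Let $P_2$ be what remains. It has no long curve, and by Lemma 2.2(1) it suffices to show that it is $4L$-decomposable. Removing hanging trees does not change the distances between the remaining cells. So the new router, when present, is an $(N(m'),\rho')$-router in $P_2$.

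The rungs of $P_2$ come from those of $\Gamma_1$, with one more for each crossing of a cut arc with $G$. By (2.1) and (3.1),
$$\ell(\partial P_2)=O(m^2\rho\lambda^3)=O\Big(\frac{mL}{c_2\lambda^3}\Big).$$
For $c_2$ large enough, this is at most $m'L$.

If $m'<1$, then $P_2$ is $4L$-decomposable by Lemma 2.2(2). If $m'\ge1$, then $P_2$ satisfies the hypotheses of the theorem with parameters $(m',\rho')$, and $m'\le m/2$. By induction it has a $4L$-decomposable trimming. As $P_2$ has no long curve, this trimming is $P_2$ itself. ∎
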